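\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\numberwithin{equation}{section}

\begin{document}

\title[On Shimura's Period Conjecture in Degree Two]{On Shimura's Period Conjecture for Quaternionic Modular Forms of Degree Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
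We prove the analogue of Shimura's period conjecture for the inner forms of $\mathrm{PGSp}_4$ over a totally real field. For an arithmetic eigenform of general type and weight at least six, the Petersson norm is, up to an algebraic number, a product of invariants indexed by the real places at which the quaternion algebra splits. These invariants depend only on the Hecke eigenvalues. As an application, we express the critical values of the standard $L$-function by the periods predicted by Deligne.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Petersson norms of quaternionic modular forms. They are the periods in the algebraicity theorems and the $p$-adic measures for standard $L$-functions, both for Siegel modular forms (\cite{Sh00,BS}) and for quaternionic ones (\cite{BJ,Ji}). The doubling method behind these results needs the doubled group to act on a Hermitian symmetric space. Over a totally real field this fails as soon as the quaternion algebra splits at some real places and ramifies at others. For forms of degree one, Shimura \cite{Sh83} conjectured that the Petersson norm is then a product of local invariants over the split real places. This was proved by Harris \cite{Ha93} and Yoshida \cite{Yo95} under mild hypotheses, and Lin \cite{Li} has extended it to unitary groups. All these groups are of type A. We treat the type $\mathrm{C}_2$, which to our knowledge is the first case of another type.

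Let $F\neq\Q$ be a totally real field of degree $d$ with set of real places $\ba$. For a quaternion algebra $B$ over $F$, let $S_B\subset\ba$ be the set of split real places and put
\[
G_B=\{g\in\GL_2(B):gg^{\ast}=1\}.
\]
Then $G_B(F_v)$ is $\Sp_4(\R)$ for $v\in S_B$ and the compact group $\Sp(2)$ for the other $v\in\ba$. The adjoint groups $\overline{G}_B$ are inner forms of $\mathrm{PGSp}_4=\mathrm{SO}_5$. When $S_B=\ba$, this is the analogue over $F$ of Case II of Jin \cite{Ji} with $n=1$.

Fix a cuspidal automorphic representation $\Pi$ of $\GL_4$ over $F$ whose exterior square $L$-function has a pole at $s=1$. We assume that at each $v\in\ba$ its parameter restricts to $\C^{\times}$ as the sum of the characters $(z/\overline{z})^{\pm a_{1,v}}$ and $(z/\overline{z})^{\pm a_{2,v}}$, where
\[
a_{1,v}=\frac{k_{1,v}+k_{2,v}-3}{2},\qquad a_{2,v}=\frac{k_{1,v}-k_{2,v}+1}{2},
\]
for integers $k_{1,v}\geq k_{2,v}\geq 6$ of the same parity. So $\Pi$ carries the Hecke eigenvalues of a Hilbert--Siegel cusp form of general type, of trivial central character and of weight $(k_{1,v},k_{2,v})_v$. Scalar weights are allowed. Our main results are the following.

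\begin{thm}
(Theorems \ref{main}, \ref{deligne}) There are positive real numbers $q_v$ $(v\in\ba)$, depending only on $\Pi$, with the following properties.\\
(1) Let $B$ be any quaternion algebra over $F$, and $\sigma$ a holomorphic automorphic representation of $\overline{G}_B$ with parameter $\Pi$. For all arithmetic modular forms $f,h$ belonging to $\sigma$,
\[
\langle f,h\rangle\in\Qb\cdot\prod_{v\in S_B}q_v.
\]
(2) Suppose that such a $\sigma$ exists with $|S_B|=1$, as it does when $d$ is odd or $\Pi$ is square integrable at a finite place. Let $\chi$ be a Hecke character of finite order, and $m$ an integer which is critical for $M^{\st}\otimes\chi$. Then
\[
L(m,\Pi,\st\otimes\chi)\in\Qb\cdot c^+\big(\mathrm{Res}_{F/\Q}(M^{\st}\otimes\chi)(m)\big).
\]
Here:
\begin{itemize}
\item arithmeticity is defined by values at CM points (Definition \ref{arith}), and $\langle\,,\rangle$ is the Petersson product for the measure of total volume one;
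\item $L(s,\Pi,\st\otimes\chi)$ is the standard $L$-function, of degree five;
\item $M^{\st}$ is the rank five summand of $\wedge^2M(3)$, where $M$ is the motive of $\sigma$ in the cohomology of the Shimura threefold of $\overline{G}_B$, and $c^+$ is Deligne's period.
\end{itemize}
\end{thm}

No condition is imposed at the finite places. In particular the norm does not change when the finite ramification of $B$, or the member of a local $L$-packet, is changed.

Section \ref{s2} contains the preliminaries. In Section \ref{s3} we consider dual pairs with a compact member at every real place. Their theta kernels are holomorphic and arithmetic, so the Rallis inner product formula writes an $L$-value as a product of \emph{two} Petersson norms. This use of theta lifts goes back to Shimura \cite{Sh81} and Harris \cite{Ha07}. For a quaternionic pair it exchanges $S_B$ with its complement and type C with type D, which does not yet separate the places. In degree two, however, the group of type D is isogenous to a special unitary group in four variables. Furusawa and Morimoto \cite{FM} used the same pair and isogeny to study Bessel periods. A unitary pair can have places at which both members are compact, and in Section \ref{s4} three successive unitary lifts separate the places. The result of that section is a case of the factorization studied by Lin, whose regularity hypotheses exclude scalar weights. Section \ref{s5} combines the two steps and removes the auxiliary choices by base change. The application to special values is in Section \ref{s6}.

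We do not prove the conjecture in degree greater than two, where the isogeny has no analogue. Nor do we treat $k_{2,v}\leq5$, or the action of $\mathrm{Aut}(\C)$ on our relations.

\section{Quaternionic Modular Forms and Periods}
\label{s2}

This section fixes the groups, recalls arithmeticity and the classification of automorphic representations, and attaches a period to each representation that we shall meet.

\subsection{Notation and algebraic groups}

Let $\A$ and $\A_{\bh}$ be the adeles and the finite adeles of $F$. We write $x\sim y$ if $x/y\in\Qb^{\times}$. For $x\in\C^{\times}$, let $[x]$ be the class of $\log|x|$ in the $\Q$-vector space $\R/\log|\Qb^{\times}|$. For positive $x,y$, the equality $[x]=[y]$ means $x\sim y$. All $L$-functions are taken without their archimedean factors and without finitely many others.

The letter $K$ denotes a CM quadratic extension of $F$, with quadratic character $\chi_K$, such that $\Pi\otimes\chi_K\not\cong\Pi$. Then the base change $\Pi_K$ is cuspidal. Moreover $L(1,\Pi,\st\otimes\chi_K)$ is finite and nonzero. Indeed, this holds for $L(1,\Pi\times\Pi\otimes\chi_K)$, and neither its symmetric square factor nor its exterior square factor vanishes at $s=1$ (\cite{Sha}).

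Suppose that $K$ embeds in $B$. Write $B=(K/F,\delta)$, and let $X$ be the hermitian space $\langle1,1,1,\delta\rangle$ over $K$. It is definite on $S_B$ and has real rank one at the other real places. By \cite[(10.35) and \S15.D]{KMRT} there is a skew-hermitian space $V$ of rank three over $B$, with discriminant field $K$, such that
\begin{equation}
\label{iso}
\mathrm{PGU}(V)^0\cong\mathrm{PGU}(X).
\end{equation}
The group $\U(V)(F_v)$ is $\mathrm{O}(6)$ for $v\in S_B$ and $\mathrm{O}^{\ast}(6)$ for the other $v\in\ba$. It is split at the places which split in $K$. An isomorphism \eqref{iso} with some hermitian space exists exactly when the Clifford algebra of $V$ splits over $K$. It therefore exists also for every space which is locally similar to $V$.

\subsection{Arithmetic modular forms}

Let $\mathbb{T}$ be a torus over $\Q$ with $\mathbb{T}(\R)$ compact. A cocharacter $\mu$ turns the representations of $\mathbb{T}$ into CM motives of weight zero over $\Qb$. Let
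\[
\mathfrak{P}(\mu)\in\mathbb{T}(\C)/\mathbb{T}(\Qb)
\]
be the element which carries their Betti $\Qb$-structures to their de Rham $\Qb$-structures. It is additive in $\mu$ and functorial in $\mathbb{T}$. As its target is uniquely divisible, it extends to $\mu\in X_{\ast}(\mathbb{T})\otimes\Q$.

Let $G$ be one of the groups above, a unitary group for $K/F$, or a symplectic group. Fix an invariant complex structure on the connected symmetric space $\mathcal{D}$ of $G(F\otimes\R)$, and a CM point as base point. A modular form of weight $\rho$ is a holomorphic section of the homogeneous vector bundle $\mathcal{V}_{\rho}$ on $\mathcal{D}$ which has moderate growth and is invariant under a congruence subgroup. The weight includes representations of the compact factors. A CM point $z$ is fixed by a maximal torus $\mathbb{T}_z$ of $\mathrm{Res}_{F/\Q}G^{\mathrm{der}}$, and its adjoint Hodge cocharacter lifts uniquely to $\mu_z\in X_{\ast}(\mathbb{T}_z)\otimes\Q$. Since $z$ is an algebraic point of the compact dual, the fibre $\mathcal{V}_{\rho,z}$ is a representation of $\mathbb{T}_z$ over $\Qb$.

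\begin{defn}
\label{arith}
A modular form $f$ is \emph{arithmetic} if $f(z)\in\mathfrak{P}(\mu_z)\mathcal{V}_{\rho,z}(\Qb)$ for all CM points $z$.
\end{defn}

We need three standard facts (\cite{Mi88,Mi90,Ha86,Sh00}).
\begin{itemize}
\item[(A1)] The arithmetic forms of a given weight and level are a $\Qb$-structure on the space of all such forms. Translation by an element of $G^{\mathrm{ad}}(F)$ which preserves the complex structure preserves arithmeticity.
\item[(A2)] Consider a Siegel or Hilbert--Siegel modular form of integral or half-integral weight $\rho$, where a scalar $t$ acts in $\rho$ by $t^e$. If its Fourier coefficients are algebraic, it is $\pi^{-e/2}$ times an arithmetic form.
\item[(A3)] The Maass--Shimura derivatives of an arithmetic form, taken along algebraic elements of $\mathfrak{p}^+$, satisfy the condition of Definition \ref{arith} for their own weight.
\end{itemize}
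The power of $\pi$ which usually appears in (A3) is absorbed by the normalization (A2). Petersson products are formed with an algebraic invariant hermitian form on $\rho$ and with total volume one.

\subsection{Automorphic representations}

Fix a CM type of $K$. The letter $\eta$ always denotes a Hecke character of $K$ with $\eta|_{\A^{\times}}=\chi_K$. Its \emph{type} is the vector $t\in(\frac12+\Z)^{\ba}$ with $\eta_v(z)=(z/\overline{z})^{t_v}$. By twisting with automorphic characters of $\U(1)$, we can prescribe the type and make $\eta$ as ramified as we like at a given nonsplit finite place.

A \emph{parameter of degree $n$} is either a single character $\Phi=\eta_1$, or an isobaric sum $\Phi=\Pi_K\boxplus\eta_1\boxplus\dots\boxplus\eta_{n-4}$ whose exponents $\lambda_{1,v}>\dots>\lambda_{n,v}$ at each $v\in\ba$ are distinct. We put $|\lambda|=(\sum_i\lambda_{i,v})_v$. Let $X$ be a hermitian space of dimension $n$. A representation of $\U(X)(\A)$ \emph{has parameter $\Phi$} if, at almost all places, its base change is $\Phi\otimes\xi$ for a Hecke character $\xi$ with $\xi|_{\A^{\times}}=\chi_K^n$. A representation of $\overline{G}_B(\A)$ has parameter $\Pi$ if almost all of its Satake parameters are those of $\Pi$.

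\begin{thm}[\cite{Ar,Is,Mo,KMSW,Ca}]
\label{class}
The discrete automorphic representations of $\overline{G}_B$ with parameter $\Pi$, and those of $\U(X)$ with parameter $\Phi$, are cuspidal and everywhere tempered. They occur with multiplicity one, and their components lie in the local $L$-packets of the parameter. For the parameters $\Pi$ and $\Pi_K$, every restricted tensor product of members of these packets occurs.
\end{thm}

The results assumed in \cite{Ar,Mo} are supplied by \cite{AGIKMS,HD}. If $\Pi_v$ is unramified, its packet is empty for the nonsplit group and consists of one unramified representation for the split group.

We call a representation $\sigma$ as in Theorem \ref{class} \emph{holomorphic} if, on the identity component, each archimedean component contains a holomorphic discrete series. This is no condition at a compact place. Let $\rho$ be the lowest type of that discrete series. The holomorphic vectors of type $\rho$ in $\sigma$ restrict to modular forms on $\mathcal{D}$, and we denote the space of these forms by $\mathcal{S}(\sigma)$. By Theorem \ref{class}, a holomorphic $\sigma$ with parameter $\Pi$ exists on $\overline{G}_B$ whenever $B$ is split at all finite places.

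\begin{lem}
\label{period}
Let $\sigma$ be holomorphic. Assume that its group is anisotropic, or that its parameter is $\Pi$ or $\Pi_K$. Then $\mathcal{S}(\sigma)$ is spanned by arithmetic forms, and there is a number $Q(\sigma)>0$ such that
\[
\langle h,f\rangle\in Q(\sigma)\Qb
\]
for every arithmetic $f\in\mathcal{S}(\sigma)$ and every arithmetic modular form $h$ of weight $\rho$. If the group is totally definite, then $Q(\sigma)\sim1$.
\end{lem}

\begin{proof}
Call an adelic form arithmetic if all its translates by $G(\A_{\bh})$ restrict to arithmetic forms on $\mathcal{D}$. By (A1) this defines a $G(\A_{\bh})$-stable $\Qb$-structure on the admissible module of holomorphic adelic forms of weight $\rho$. The finite part $\sigma_{\bh}$ occurs exactly once as a subquotient of this module. For cusp forms this is Theorem \ref{class}, and a cuspidal parameter cannot come from a proper Levi subgroup, by the theorem of Jacquet and Shalika. So the orthogonal projection onto $\sigma_{\bh}$ is the only equivariant projection onto a submodule of that class. It is therefore defined over $\Qb$, and the first assertion follows. By Schur's lemma the Petersson product on the $\Qb$-form of $\sigma_{\bh}$ is a positive multiple $Q(\sigma)$ of a $\Qb$-valued form.

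Now lift $f$ to an arithmetic adelic form $\mathbf{f}$ in $\sigma$, of a neat level. Average $h$ over the corresponding arithmetic group, and extend it by zero on the other connected components. This gives an arithmetic adelic form whose product with $\mathbf{f}$ is a nonzero rational multiple of $\langle h,f\rangle$. Projecting it to $\sigma_{\bh}$ proves the formula. In the totally definite case $\mu_z=0$, so arithmetic forms have algebraic values.
\end{proof}

\section{Theta Lifts and the Doubling Method}
\label{s3}

We consider two kinds of dual pairs $(G,G')$, together with a holomorphic representation $\sigma$ as in Lemma \ref{period}.\\
(Case U) $G=\U(X)$ and $G'=\U(Y)$, where $\dim X=n$, $\dim Y=n+1$ and $Y$ is anisotropic. Here $\sigma$ has parameter $\Phi$. The splitting over $G$ is given by the character $\xi\eta$, where $\eta$ is not a summand of $\Phi$. We put
\[
\mathcal{L}=\pi^{-nd}L(1,\Phi\otimes\eta^{-1}).
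\]
(Case Q) $G=G_B$ and $G'=\U(V)$, where $V$ is similar to the space in \eqref{iso}. Here $\sigma$ is a representation of $\overline{G}_B$ with parameter $\Pi$, pulled back to $G$. We put
\[
\mathcal{L}=\pi^{-3d}L(1,\Pi,\st\otimes\chi_K).
\]
In both cases $\mathcal{L}$ is finite and nonzero. Let $\omega$ be the Weil representation. We assume that for each $v\in\ba$ at least one of $G(F_v)$, $G'(F_v)$ is compact, and that the holomorphic part of $\sigma_v$ occurs in $\omega_v$, paired with a discrete series of $G'(F_v)$.

\subsection{The theta kernel}

The pair lies in a symplectic group of degree $N$ over $\Q$, where $N=dn(n+1)$ in Case U and $N=12d$ in Case Q. By our assumption there is a complex structure on the symmetric space $\mathcal{D}'$ of $G'$ for which $\mathcal{D}\times\mathcal{D}'$ embeds holomorphically in the Siegel space of degree $N$. The lowest types of $\sigma_{\infty}$ and of its partner meet in a space $\mathcal{H}\cong\rho\boxtimes\rho'$ of homogeneous harmonic polynomials in the Fock model (\cite{KV,LPTZ}). For a finite Schwartz function $\varphi$, the theta functions attached to $\mathcal{H}\otimes\varphi$ form a holomorphic modular form $\Theta_{\varphi}$ of weight $\rho\boxtimes\rho'$ on $\mathcal{D}\times\mathcal{D}'$.

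At a pair $(z,z')$ of CM points, the cocharacter of the large symplectic group is
\begin{equation}
\label{mu}
\mu_z+\mu_{z'}+\nu,
\end{equation}
where $\nu$ is central. We fix signs so that \eqref{mu} acts on the Fock model with positive weights. In Case Q we have $\nu=0$, because at each real place the complex structure comes from the noncompact member, which is semisimple. In Case U, $\nu$ is a rational cocharacter of the centre $Z=\mathrm{Res}_{F/\Q}\U(1)$. Let $\kappa\in X^{\ast}(Z)\otimes\Q$ be the character by which $Z$ acts on $\mathcal{H}$ through the metaplectic group, before the twist by the splitting characters. The CM type identifies both $X^{\ast}(Z)$ and $X_{\ast}(Z)$ with $\Z^{\ba}$. Define a bilinear map
\[
P:\Q^{\ba}\times\Q^{\ba}\to\R/\log|\Qb^{\times}|,\qquad P(x,y)=\pm[x(\mathfrak{P}(y))].
\]
The sign is universal and is fixed by the next lemma; its value will not matter. In Case Q we read $P(\kappa,\nu)$ as zero.

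\begin{lem}
\label{kernel}
There is a constant $c$ with $[c]=-\frac{N}{4}[\pi]+P(\kappa,\nu)$ such that, for every $\Qb$-valued $\varphi$, the form $c^{-1}\Theta_{\varphi}$ is a finite sum of products of arithmetic forms on $\mathcal{D}$ and on $\mathcal{D}'$.
\end{lem}

\begin{proof}
Give the Fock model the $\Qb$-structure generated under $\mathfrak{p}^+$ by the Gaussian $\phi_0$ and the vectors $\sqrt{\pi}\,x_i\phi_0$. The hermitian form is $\Qb$-valued on it, and $\mathcal{H}$ is defined over $\Qb$. The theta series of $\phi_0$ and of $(x_i\phi_0)_i$ are Siegel modular forms with algebraic Fourier coefficients, with $e=N/2$ and $e=N/2+1$ respectively. By (A2) and (A3), $\pi^{N/4}$ times the theta series of any homogeneous piece of the Fock model satisfies the condition of Definition \ref{arith} on the Siegel space.

By \eqref{mu}, the period in that condition at $(z,z')$ is $\mathfrak{P}(\mu_z)\mathfrak{P}(\mu_{z'})\mathfrak{P}(\nu)$. Each factor preserves $\mathcal{H}$, and the last one acts on it by the scalar $\kappa(\mathfrak{P}(\nu))$. So $c^{-1}\Theta_{\varphi}$ is arithmetic at all pairs of CM points. Expand it in products of arithmetic basis vectors. Since CM points are dense, the coefficients are algebraic.
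\end{proof}

\subsection{The inner product formula}

Let $\theta(\phi,f)$ be the integral of the theta function of $\phi\in\omega$ against $\overline{f}$ over $G(F)\backslash G(\A)$. Skew-hermitian spaces over $B$ do not satisfy the Hasse principle. In Case Q we therefore let $\theta_j$ run over the lifts to the finitely many spaces which are locally isometric to $V$. In Case U there is only one $j$.

These lifts are cuspidal. Indeed, $G'$ is anisotropic except in Case Q with $S_B=\emptyset$. There the constant term is a lift to rank one, and the representation of $\Sp(2)$ of highest weight $(k_{1,v}-3,k_{2,v}-3)$ does not pair with $\mathrm{O}^{\ast}(2)$ when $k_{2,v}>3$.

The Rallis inner product formula states that, for $f$ in $\sigma$ and a large finite set $\Sigma\supset\ba$ of places,
\begin{equation}
\label{rallis}
\sum_j\|\theta_j(\phi,f)\|^2=r\,\frac{L^{\Sigma}}{\Lambda^{\Sigma}}\int_{G(F_{\Sigma})}\langle\omega(g)\phi,\phi\rangle\overline{\langle gf,f\rangle}\,dg,\qquad r\in\Q_{>0}.
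\end{equation}
The automorphic quotients, and the hyperspecial subgroups outside $\Sigma$, have volume one. The number $L^{\Sigma}$ is the $L$-value in the definition of $\mathcal{L}$, and
\[
\Lambda^{\Sigma}=\prod_{i=2}^{n+1}L^{\Sigma}(i,\chi_K^i)\quad\text{(Case U)},\qquad
\Lambda^{\Sigma}=\zeta_F^{\Sigma}(2)L^{\Sigma}(3,\chi_K)\zeta_F^{\Sigma}(4)\quad\text{(Case Q)}.
\]
The formula is the doubling integral at $s=\frac12$ combined with the Siegel--Weil formula. For Case U see \cite{Ic,GQT}, and for split $B$ see \cite{KR,GQT}. For a division algebra see \cite[Theorem 3.4]{Ya13} and \cite[Lemma 10.1]{Ya14}, and also the accounts in \cite{IP,FM}. The local integrals converge absolutely because $\sigma$ is tempered.

\begin{prop}
\label{product}
Suppose that $\sigma$ has an irreducible holomorphic automorphic constituent on $G(\A)$ for which no local integral in \eqref{rallis} at a finite place vanishes identically. Then there are finitely many arithmetic forms $f_i'$, not all zero, each of which is the restriction to $\mathcal{D}'$ of a theta lift of $\sigma$ of weight $\rho'$, such that
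\[
[Q(\sigma)]+\Big[\sum_i\langle f_i',f_i'\rangle\Big]+P(\kappa,2\nu)=[\mathcal{L}].
\]
\end{prop}

\begin{proof}
Give open compact subgroups rational volume. By the Gauss--Bonnet formula the archimedean measure is then a rational multiple of the Euler--Poincar\'e measure, so formal degrees are rational. Take $\phi\in\mathcal{H}\otimes\varphi$, and take for $f$ a coordinate of a holomorphic form $\mathbf{f}$ of weight $\rho$. As $\mathcal{H}$ lies in the isotypic part of our discrete series, Schur orthogonality evaluates the archimedean integral. It is not identically zero, and it is algebraic on algebraic vectors. Hence some lift is nonzero. By linearity we may assume that $\phi$ and the coordinate are algebraic and that $\mathbf{f}$ is arithmetic.

For $g\in G(\A_{\bh})$ the numbers $\langle\omega(g)\varphi,\varphi\rangle$ and $\langle gf,f\rangle/Q(\sigma)$ are algebraic, the latter by Lemma \ref{period}. A local doubling integral with algebraic data is a rational function with algebraic coefficients, and we evaluate it at a point of absolute convergence. So the integral in \eqref{rallis} lies in $Q(\sigma)\Qb$. By the Siegel--Klingen theorem, $\Lambda^{\Sigma}\sim\pi^{dn(n+3)/2}$ in Case U and $\Lambda^{\Sigma}\sim\pi^{9d}$ in Case Q. Thus in both cases the right side of \eqref{rallis} is $\sim\pi^{-N/2}\mathcal{L}\,Q(\sigma)$.

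On the other side, $\theta_j(\phi,f)$ is an algebraic combination of the coordinates of the Petersson product of $\Theta_{\varphi}$ with $\mathbf{f}$ in the first variable. Passing to other connected components only translates $\varphi$ and $\mathbf{f}$, and the components have rational volumes. By Lemmas \ref{period} and \ref{kernel}, this product is $cQ(\sigma)$ times an arithmetic form on each component. So the left side of \eqref{rallis} is $|c|^2Q(\sigma)^2\sum_i\langle f_i',f_i'\rangle$, where we have absorbed positive algebraic constants in the $f_i'$. Comparing the two sides proves the proposition.
\end{proof}

The hypothesis will be checked with the following known criterion (compare \cite[\S11]{GQT}).

\begin{lem}
\label{local}
Let $v$ be finite. If a tempered irreducible representation of $G(F_v)$ has a nonzero local theta lift to $G'(F_v)$, then its local integral is not identically zero.
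\end{lem}

\begin{proof}
The doubling integral is a nonzero functional on the degenerate principal series $I(\frac12)$. Our integral is its restriction to the submodule $R$ of Siegel--Weil sections. At a split place in Case U we have $R=I(\frac12)$. Otherwise $I(\frac12)/R$ is the module of Siegel--Weil sections of the complementary space in the companion Witt tower, or zero if there is no such space (\cite[\S5]{SZ}). If the integral vanished on $R$, the representation would lift to that space too. The dimensions of the two spaces add up to $2n$ in Case U, to $10$ in Case Q with $B_v$ split, and to $5$ over $B_v$ if $B_v$ is a division algebra. The conservation relation of \cite{SZ} requires at least $2n+2$, $12$ and $7$ respectively.
\end{proof}

\section{Period Relations for Unitary Groups}
\label{s4}

In this section we factor the periods of the representations of unitary groups with parameter $\Pi_K$. For $T\subset\ba$, let $1_T\in\Z^{\ba}$ be its characteristic function.

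By a \emph{datum} $(\sigma,\Phi,T)$ we mean an automorphic representation $\sigma$ of some $\U(X)$, with parameter $\Phi$, of the following kind. The group is compact at the real places outside $T$. At $v\in T$ it is $\U(1,n-1)$, and $\sigma_v$ is, up to twist, the holomorphic discrete series with Harish-Chandra parameter $(\lambda_{1,v};\lambda_{2,v},\dots,\lambda_{n,v})$. We require $T\neq\ba$ unless $\Phi=\Pi_K$, and $T=\emptyset$ if $n=1$. Put
\[
\alpha(\sigma)=[Q(\sigma)]+\tfrac{2}{n}P(|\lambda|,1_T).
\]
Thus $\alpha(\sigma)=0$ if $T=\emptyset$, and $\alpha(\sigma)=[Q(\sigma)]$ if $\Phi=\Pi_K$.

\begin{defn}
Let $R\subset\ba$, with $R=\emptyset$ if $n=1$. A character $\eta$ of type $t$ is \emph{adapted} to $(\Phi,R)$ if:
\begin{itemize}
\item[(a)] $\lambda_{1,v}>t_v>\lambda_{2,v}$ for $v\in R$, and $t_v\notin[\lambda_{n,v},\lambda_{1,v}]$ for $v\notin R$;
\item[(b)] at some nonsplit finite place $w$, the character $\eta_w$ is not a constituent of the local parameter of $\Phi$.
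\end{itemize}
In that case we put $e_v=\mathrm{sgn}(\lambda_{n,v}-t_v)$ and
\[
\beta(\Phi,\eta)=[\pi^{-nd}L(1,\Phi\otimes\eta^{-1})]-P(|\lambda|-nt,e)+2P(t,1_R).
\]
\end{defn}

\begin{prop}
\label{step}
Let $(\sigma,\Phi,T)$ be a datum, and let $T'\neq\ba$ be disjoint from $T$. If $\eta$ is adapted to $(\Phi,T\cup T')$, then there is a datum $(\tau,\Phi\boxplus\eta,T')$ with
\[
\alpha(\sigma)+\alpha(\tau)=\beta(\Phi,\eta).
\]
\end{prop}

\begin{proof}
We choose $Y$ place by place. Before the twist by the splitting character, $\sigma_v$ has infinitesimal character $(\lambda_{i,v}-t_v)_i$. Its entries are nonzero integers; let $r$ of them be positive. The correspondence for compact pairs \cite{KV} gives the following.

If $v\notin T'$, then $\U(X)(F_v)=\U(r,n-r)$, with $r=1$ on $T$ and $r\in\{0,n\}$ elsewhere. The representation $\sigma_v$ occurs for a definite $Y_v$ of suitable sign. The cocharacter \eqref{mu} is $\frac12(1^r,(-1)^{n-r})$ on $X_v$, so $2\nu_v=(2r-n)/n$.

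If $v\in T'$, then $X_v$ is definite and $r=1$. The representation $\sigma_v$ occurs for a suitable $Y_v$ with group $\U(1,n)$. Its partner is the holomorphic discrete series with parameter $(\lambda_{1,v}-t_v;0,\lambda_{2,v}-t_v,\dots,\lambda_{n,v}-t_v)$. The cocharacter is $\frac12(1,(-1)^n)$ on $Y_v$, so $2\nu_v=\frac{2}{n+1}-1$. Altogether
\[
\kappa=|\lambda|-nt,\qquad2\nu=e+\tfrac2n1_T+\tfrac{2}{n+1}1_{T'}.
\]

At a split finite place the local lift is nonzero. At a nonsplit one it is nonzero for at least one of the two spaces $Y_v$, by the conservation relation, and for almost all $v$ the unramified space will do. At the place $w$ of (b) it is nonzero for both spaces, by \cite[Theorem 4.4]{GI}. We can therefore choose $Y_w$ so that the local spaces come from a global $Y$. This space is anisotropic since $T'\neq\ba$.

By Lemma \ref{local}, Proposition \ref{product} applies. The lift $\tau$ is irreducible by Howe duality, and the unramified correspondence shows that it has parameter $\Phi\boxplus\eta$. Lemma \ref{period} for $\tau$ now gives
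\[
[Q(\sigma)]+[Q(\tau)]+P\big(|\lambda|-nt,\ e+\tfrac2n1_T+\tfrac2{n+1}1_{T'}\big)=[\mathcal{L}].
\]
Expand this by bilinearity, writing $|\lambda|-nt=(|\lambda|+t)-(n+1)t$ in the last term. The result is the assertion.
\end{proof}

For $n=1$ and $\Phi=\eta'$ of type $t'$, the proposition recovers the theorem of Damerell and Shimura in the form
\[
[\pi^{-d}L(1,\eta'\eta^{-1})]=P\big(t'-t,\mathrm{sgn}(t'-t)\big).
\]
If $\eta$ is adapted both to $(\Phi,R)$ and to $(\Phi\boxplus\eta',R)$, then $\mathrm{sgn}(t'-t)=e$. Hence
\begin{equation}
\label{drop}
\beta(\Phi\boxplus\eta',\eta)=\beta(\Phi,\eta).
\end{equation}

We abbreviate $\beta(\eta)=\beta(\Pi_K,\eta)$. For $j=1,2,3$, let $\mathcal{E}_j(R)$ be the set of characters adapted to $(\Pi_K,R)$ with $t_v=a_{2,v}+j$ for all $v\in R$. These sets are nonempty because $a_{1,v}-a_{2,v}=k_{2,v}-2\geq4$. This is the reason for our bound on the weight.

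\begin{prop}
\label{unitary}
There are classes $x_v^K$ $(v\in\ba)$, independent of the CM type, such that:\\
(1) $\beta(\eta)=\sum_{v\in R}x_v^K$ for all $R\subset\ba$ and $\eta\in\mathcal{E}_2(R)$;\\
(2) $[Q(\tau)]=\sum_{v\in T}x_v^K$ for every datum $(\tau,\Pi_K,T)$.
\end{prop}

\begin{proof}
The totally definite space $\langle1,1,1,1\rangle$ is quasi-split at all finite places. So Theorem \ref{class} provides a datum $(\sigma_4,\Pi_K,\emptyset)$. We call a member of $\mathcal{E}_3(R)$ large if $|t_v|$ is large for $v\notin R$ and it is highly ramified at a fixed nonsplit place.

First let $R\neq\ba$ and $\eta\in\mathcal{E}_1(R)\cup\mathcal{E}_2(R)$. Every sufficiently large $\eta^+\in\mathcal{E}_3(R)$ is adapted to $(\Pi_K\boxplus\eta,R)$. Proposition \ref{step} gives data
\[
(\sigma_4,\Pi_K,\emptyset),\qquad(\sigma_5,\Pi_K\boxplus\eta,R),\qquad(\sigma_6,\Pi_K\boxplus\eta\boxplus\eta^+,\emptyset),
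\]
and by \eqref{drop} we have $\beta(\eta)=\alpha(\sigma_5)=\beta(\eta^+)$. So $\beta$ takes a single value $\beta_R$ on $\mathcal{E}_1(R)$, on $\mathcal{E}_2(R)$ and on the sufficiently large members of $\mathcal{E}_3(R)$. Note that $\beta_{\emptyset}=0$. Put $x_v^K=\beta_{\{v\}}$.

Next let $R$ be the disjoint union of two nonempty sets $T_1,T_2$, and let $\eta_2\in\mathcal{E}_2(R)$ have sign vector $e$. Choose $\eta_1\in\mathcal{E}_1(T_1)$ of type $e_v(a_{1,v}+1)$ at each $v\notin T_1$, and highly ramified at a place where $\eta_2$ satisfies (b). Then $\eta_2$ is adapted to $(\Pi_K\boxplus\eta_1,R)$. A sufficiently large $\eta_3\in\mathcal{E}_3(T_2)$ is adapted to $(\Pi_K\boxplus\eta_1\boxplus\eta_2,T_2)$. Lifting $\sigma_4$ successively with $\eta_1,\eta_2,\eta_3$, we obtain data $\sigma_5,\sigma_6,\sigma_7$ whose sets of noncompact places are $T_1,T_2,\emptyset$. They satisfy
\[
\alpha(\sigma_5)=\beta(\eta_1),\qquad\alpha(\sigma_5)+\alpha(\sigma_6)=\beta(\eta_2),\qquad\alpha(\sigma_6)=\beta(\eta_3).
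\]
Hence $\beta(\eta_2)=\beta_{T_1}+\beta_{T_2}$, and (1) follows by induction on $|R|$. For (2), apply Proposition \ref{step} to $\tau$ with $T'=\emptyset$ and $\eta\in\mathcal{E}_2(T)$.

It remains to vary the CM type. Since $|\lambda|=0$ for $\Pi_K$, we have
\begin{equation}
\label{beta}
\beta(\eta)=[\pi^{-4d}L(1,\Pi_K\otimes\eta^{-1})]+P(t,y),\qquad y_v=\sum_{i=1}^4\mathrm{sgn}(\lambda_{i,v}-t_v).
\end{equation}
Changing the CM type at a place $u$ changes the signs of $t_u$, of $y_u$ and of the $u$-th basis vectors of $X^{\ast}(Z)$ and $X_{\ast}(Z)$. So the right side of \eqref{beta} does not depend on the CM type. It is also invariant under $\eta\mapsto\eta^{-1}$, because $\Pi$ is self-dual. Let $\eta\in\mathcal{E}_2(\{v\})$. After the change at $u$, the new set $\mathcal{E}_2(\{v\})$ contains $\eta$ if $u\neq v$, and $\eta^{-1}$ if $u=v$. Thus $x_v^K$ is unchanged.
\end{proof}

\section{The Main Result}
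\label{s5}

We return to quaternionic modular forms. Call $K$ \emph{admissible} if no finite place at which $\Pi$ ramifies splits in $K$, and put
\[
\ell^K=[\pi^{-3d}L(1,\Pi,\st\otimes\chi_K)].
\]
If $\overline{G}_B$ has a representation with parameter $\Pi$, then every admissible $K$ embeds in $B$. At the finite places where $B$ ramifies we have to choose $K$ with more care. The following is a local form of the computation of Bessel periods in \cite{FM}.

\begin{lem}
\label{ramified}
Let $v$ be a finite place at which $B$ ramifies, and $\sigma_v^0$ a tempered irreducible representation of $G=G_B(F_v)$. There is a quadratic field extension $K_v/F_v$ such that $\sigma_v^0$ has a nonzero theta lift to the skew-hermitian space of rank three with discriminant field $K_v$.
\end{lem}

\begin{proof}
The hermitian plane $W=B_v^2$ is isotropic. The stabilizer of a nonzero isotropic vector $w_0$ is a unipotent group $\mathcal{N}$, isomorphic to the space of pure quaternions. Its characters $\psi_y$ are indexed by the pure quaternions $y$. The conjugates of $\mathcal{N}$ generate $G$, so $\mathcal{N}$ acts nontrivially on the contragredient of $\sigma^0_v$. By Frobenius reciprocity, $\sigma_v^0$ is a quotient of the compact induction $\mathrm{ind}_{\mathcal{N}}^G\psi_y$ for some $y\neq0$.

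Let $K_v=F_v(y)$, and let $V_v$ be the sum of the line $V_1=\langle y\rangle$ and a hyperbolic plane. In the mixed model, $\omega_v$ consists of the Schwartz functions on $W$ with values in the Weil representation of $W\otimes V_1$. The unipotent radical in $\U(V_v)$ is an extension of $V_1$ by $F_v$. Taking coinvariants for its centre restricts the functions to the isotropic cone of $W$. Then $u\in V_1$ acts on the fibre at $w$ by the Heisenberg element $w\otimes u$.

Now take coinvariants for a nontrivial character of $V_1$. The fibre at $0$ disappears, and the rest of the cone is $G/\mathcal{N}$. Since $w_0\otimes V_1$ is a Lagrangian subspace of $W\otimes V_1$, the fibre at $w_0$ becomes a line, given by evaluation at a nonzero point of $V_1$ in the Schr\"odinger model. For a suitable point, $\mathcal{N}$ acts on this line by $\psi_y$. So $\mathrm{ind}_{\mathcal{N}}^G\psi_y$ is a quotient of $\omega_v$, and hence so is $\sigma_v^0$.
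\end{proof}

\begin{prop}
\label{reciprocity}
Let $\sigma$ be a holomorphic representation of $\overline{G}_B$ with parameter $\Pi$, and $\sigma^0$ an irreducible holomorphic automorphic constituent of its pullback to $G_B(\A)$. Let $K$ be admissible, with $K_v$ as in Lemma \ref{ramified} at each finite place where $B$ ramifies. Then
\[
[Q(\sigma)]+\sum_{v\in\ba\setminus S_B}x_v^K=\ell^K.
\]
\end{prop}

\begin{proof}
Let $V$ be the space in \eqref{iso}. For $b\in F_v^{\times}$, the class of the rescaled space $bV_v$ depends only on $\chi_{K,v}(b)$. We claim that $\sigma_v^0$ lifts to $b_vV_v$ for some $b_v$.

At $v\in S_B$, for the right sign of $b_v$, it pairs with the representation of $\mathrm{O}(6)$ of highest weight $(k_{1,v}-3,k_{2,v}-3,0)$. At the other real places it pairs with a holomorphic discrete series of $\mathrm{O}^{\ast}(6)$. In both cases the infinitesimal character of the partner is $(a_{1,v}+a_{2,v},a_{1,v}-a_{2,v},0)$; see \cite{KV,LPTZ}. At a finite place ramified in $B$, the claim is Lemma \ref{ramified}. If $B_v$ is split and $K_v$ is a field, the two classes of $b_vV_v$ lie in the two Witt towers, and the claim follows from the conservation relation. If $v$ splits in $K$, then $V_v$ is split and $\sigma^0_v$ is conjugate under a similitude to an unramified representation, so it lifts. For almost all $v$ we can take $b_v=1$.

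As $\Pi\otimes\chi_K\not\cong\Pi$, there is an unramified inert place $w$ with $\sigma_w\otimes\chi_{K,w}\not\cong\sigma_w$. Then $\sigma_w$ is not induced from the kernel of $\chi_{K,w}$. So the class of $\sigma_w^0$ is fixed by a similitude whose multiplier is not a norm from $K_w$, and both classes of $b_w$ work. We can therefore arrange that $\prod_v\chi_{K,v}(b_v)=1$, and find $b\in F^{\times}$ in the class of $b_v$ for all $v$. Replace $V$ by $bV$. By Lemma \ref{local} and Proposition \ref{product},
\begin{equation}
\label{almost}
[Q(\sigma)]+\Big[\sum_i\langle f_i',f_i'\rangle\Big]=\ell^K.
\end{equation}

Each $f_i'$ comes from a theta lift to a space $V_j$ which is locally isometric to $V$. The theta lift for similitude groups extends it to a cusp form on $\mathrm{PGU}(V_j)^0\cong\mathrm{PGU}(X_j)$, as in \cite{FM}. We pull this form back to $\U(X_j)$. Its irreducible constituents $\tau$ have parameter $\Pi_K$. At the unramified places split in $K$ this is the correspondence from $\mathrm{GSp}_4$ to $\mathrm{GSO}_{3,3}$ (\cite{GT}). At the inert ones it follows from the unramified correspondence for isometry groups, because an unramified representation of $\U(X_j)(F_v)$ is determined by its restriction to the derived group.

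The group $\U(X_j)$ is compact on $S_B$. At $v\in T=\ba\setminus S_B$ it is $\U(1,3)$, and $\tau_v$ is a holomorphic discrete series with infinitesimal character $(\pm a_{1,v},\pm a_{2,v})$. So $(\tau,\Pi_K,T)$ is a datum for a suitable CM type. By Proposition \ref{unitary}, all these $\tau$ have the same period $Q'$ up to $\Qb^{\times}$, and $[Q']=\sum_{v\in T}x_v^K$. By Lemma \ref{period}, each $f_i'$ is a sum of arithmetic forms in the spaces $\mathcal{S}(\tau)$, and $\langle f'_i,f'_i\rangle\in Q'\Qb$. Substituting in \eqref{almost} completes the proof.
\end{proof}

\begin{thm}
\label{main}
There are positive real numbers $q_v$ $(v\in\ba)$, depending only on $\Pi$, such that
\[
Q(\sigma)\sim\prod_{v\in S_B}q_v
\]
for every $B$ and every holomorphic representation $\sigma$ of $\overline{G}_B$ with parameter $\Pi$.
\end{thm}

\begin{proof}
If $B$ is split at all finite places, Proposition \ref{reciprocity} applies to every admissible $K$. Taking $B=M_2(F)$ shows that $\ell=\ell^K$ does not depend on $K$. We claim that $x_v^K$ does not depend on the admissible field $K$ either, and that
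\begin{equation}
\label{total}
\ell=\sum_{v\in\ba}x_v^K.
\end{equation}

Let $K$ run over two given admissible fields. For each of them and each $v\in\ba$, choose $\eta\in\mathcal{E}_2(\{v\})$ and a place $w$ at which it satisfies (b). Choose a totally real quadratic extension $F'/F$, with character $\varepsilon$, which splits at these places $w$ and at the ramified places of $\Pi$. We also require it to ramify at some place where $\Pi$ and both fields $K$ are unramified. Then $\Pi$ stays cuspidal over $K'=KF'$. So $\Pi_{F'}$ satisfies our hypotheses and $K'$ is admissible for it. We mark its invariants with a prime.

The field of the character $\chi_K\varepsilon$ is admissible for $\Pi$. Factoring the standard $L$-function over $F'$ therefore gives $\ell'=2\ell$. Let $v_1,v_2$ be the places of $F'$ above $v$. The base change $\eta'$ of $\eta$ lies in $\mathcal{E}_2(\{v_1,v_2\})$, and its $L$-value in \eqref{beta} is the product of those for $\eta$ and $\eta\varepsilon_K$. Both of these characters lie in $\mathcal{E}_2(\{v\})$. The cocharacter $y'$ is the image of $y$ under $Z\to Z'$, and $t'$ restricts to $2t$. So $P'(t',y')=2P(t,y)$ by the functoriality of $\mathfrak{P}$. Proposition \ref{unitary} now gives
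\[
x^{K'}_{v_1}+x^{K'}_{v_2}=\beta(\eta)+\beta(\eta\varepsilon_K)=2x_v^K.
\]

Apply Proposition \ref{reciprocity} over $F'$ to a representation $\sigma'$ for the algebra ramified exactly at $v_1,v_2$. It gives $2x_v^K=2\ell-[Q(\sigma')]$ for both fields $K$, which proves the independence. Apply it next to the algebra ramified exactly at the $2d$ real places of $F'$. This group is totally definite, so we get $2\sum_vx_v^K=2\ell$. This is \eqref{total}.

Choose $q_v>0$ with $[q_v]=x_v^K$. Given $B$ and $\sigma$, weak approximation provides a field $K$ as in Proposition \ref{reciprocity}; letting it ramify at one further place ensures $\Pi\otimes\chi_K\not\cong\Pi$. That proposition and \eqref{total} give $[Q(\sigma)]=\sum_{v\in S_B}[q_v]$.
\end{proof}

By \eqref{beta}, each $q_v$ is explicit. It is the product of $\pi^{-4d}|L(1,\Pi_K\otimes\eta^{-1})|$ and a CM period, for any admissible $K$ and any $\eta\in\mathcal{E}_2(\{v\})$.

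\section{Special $L$-values and Deligne's Periods}
\label{s6}

Let $\chi$ be a Hecke character of $F$ of finite order, and $m$ a critical integer of $L(s,\Pi,\st\otimes\chi)$. The algebraicity theorem for Hilbert--Siegel modular forms (\cite{Sh00}; see \cite{HK} and the references there for vector weights and for $m\leq0$) expresses the value at $m$ by the Petersson norm for $B=M_2(F)$. By (A2) and Theorem \ref{main} it takes the form
\begin{equation}
\label{values}
L(m,\Pi,\st\otimes\chi)\in\Qb\cdot\pi^{e(m)md}\prod_{v\in\ba}q_v,\qquad
e(m)=\begin{cases}3&m\geq1,\\2&m\leq0.\end{cases}
\end{equation}
We now compare this with Deligne's conjecture \cite{De}.

Suppose that $|S_B|=1$ and that $\overline{G}_B$ has a holomorphic representation $\sigma$ with parameter $\Pi$. The Shimura variety $\mathrm{Sh}$ of $\overline{G}_B$ is a tower of projective threefolds over $F$. For each $v\in\ba$, the base change $\mathrm{Sh}\otimes_{F,v}\C$ is the Shimura variety of the algebra $B^{(v)}$ which has the finite ramification of $B$ and has $S_{B^{(v)}}=\{v\}$. This identification respects the canonical models of automorphic vector bundles (\cite{Mi90}). Let $\mathcal{W}$ be the local system of weight zero with the infinitesimal character of $\sigma_{\infty}$, and put
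\[
M=\mathrm{Hom}_{\overline{G}_B(\A_{\bh})}\big(\sigma_{\bh},H^3(\mathrm{Sh},\mathcal{W})\big).
\]
We use only its Betti and de Rham realizations, with coefficients in $\Qb\subset\C$. By Matsushima's formula and Theorem \ref{class}, it has rank four and four distinct Hodge types at each $v$. Poincar\'e duality gives a pairing $M\otimes M\to\Qb(-3)$, which is symmetric or alternating; we check below that it is alternating. Let $M^{\st}$ be the kernel of the resulting map $\wedge^2M(3)\to\Qb$. This is the motive which the Langlands--Kottwitz description of the cohomology attaches to the standard $L$-function (see \cite{KS} when $\Pi$ has a Steinberg component).

\begin{thm}
\label{deligne}
We have $c^{\pm}(\mathrm{Res}_{F/\Q}M^{\st})\sim\prod_{v\in\ba}q_v$. Consequently, for all $\chi$ and all critical $m$,
\[
L(m,\Pi,\st\otimes\chi)\in\Qb\cdot c^+\big(\mathrm{Res}_{F/\Q}(M^{\st}\otimes\chi)(m)\big).
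\]
\end{thm}

\begin{proof}
Up to $\Qb^{\times}$, Deligne's periods are products of local periods $c_v^{\pm}$ over $v\in\ba$. We compute them as Yoshida \cite{Yo01} does over $\Q$. Fix $v$, and let $\omega_1,\dots,\omega_4$ be a de Rham basis adapted to the Hodge filtration, with $\omega_1$ in the smallest step. For the Betti pairing we have
\[
(\omega_1,\omega_2)=(\omega_1,\omega_3)=0,\qquad(\omega_2,\omega_3)\sim\pi^3.
\]

The class $\omega_1$ is represented by arithmetic holomorphic forms on $\overline{G}_{B^{(v)}}$. Let $\iota$ be the real Frobenius at $v$. Its composite with the complex conjugation of the Betti coefficients is the de Rham conjugation. So $\iota\omega_1$ is represented by complex conjugates of arithmetic forms. By the Gauss--Bonnet formula, an algebraic invariant volume form on the threefold has total volume $\sim\pi^3$. Theorem \ref{main} for $B^{(v)}$ therefore gives
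\[
(\omega_1,\iota\omega_1)\sim\pi^3q_v.
\]
As $\iota$ reverses the orientation, it changes the sign of the pairing. If the pairing were symmetric, $(\omega_1,\iota\omega_1)$ would vanish. So it is alternating, and the eigenspaces $M^{\pm}$ of $\iota$ are dual Lagrangian planes.

Write $\omega_i=\omega_i^++\omega_i^-$ and $g_{ij}=(\omega_i^+,\omega_j^-)$. Then
\[
g_{11}\sim\pi^3q_v,\qquad g_{12}=g_{21},\qquad g_{13}=g_{31},\qquad g_{23}-g_{32}\sim\pi^3.
\]
The two-dimensional eigenspace of $\iota$ on $M^{\st}$ is $\wedge^2M^+\oplus\wedge^2M^-$. The step $F^1M^{\st}$ has the de Rham basis $(2\pi i)^{-3}\omega_1\wedge\omega_2$, $(2\pi i)^{-3}\omega_1\wedge\omega_3$. The determinant of the projection from $F^1M^{\st}$ to this eigenspace is, up to $\Qb^{\times}$,
\[
\pi^{-6}\big((g_{11}g_{23}-g_{13}g_{21})-(g_{11}g_{32}-g_{12}g_{31})\big)=\pi^{-6}g_{11}(g_{23}-g_{32})\sim q_v.
\]
Since $M^{\st}$ is orthogonal of weight zero, this determinant is one of the two periods $c_v^{\pm}$, by duality. The other period differs from it by the determinant of the whole comparison isomorphism, whose square is algebraic. This proves the first assertion.

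If a critical integer exists, $\chi$ has the same sign at all real places. Up to $\Qb^{\times}$, the twist by $\chi$ and $m$ then multiplies the period by $(2\pi i)^{m\dim(M^{\st}/F^m)}$ at each place. This dimension is $e(m)$, so the second assertion follows from \eqref{values}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar}
J. Arthur, The Endoscopic Classification of Representations. Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem{AGIKMS}
H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups. arXiv:2410.13504.

\bibitem{BS}
S. B\"ocherer, C.-G. Schmidt, $p$-adic measures attached to Siegel modular forms. Ann. Inst. Fourier 50 (2000).

\bibitem{BJ}
T. Bouganis, Y. Jin, Algebraicity of $L$-values attached to quaternionic modular forms. Canad. J. Math. 76 (2024).

\bibitem{Ca}
A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles. Duke Math. J. 161 (2012).

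\bibitem{De}
P. Deligne, Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales. Proc. Sympos. Pure Math. 33, Part 2, 1979.

\bibitem{FM}
M. Furusawa, K. Morimoto, On the Gross--Prasad conjecture with its refinement for $(\mathrm{SO}(5),\mathrm{SO}(2))$ and the generalized B\"ocherer conjecture. arXiv:2205.09503.

\bibitem{GI}
W. T. Gan, A. Ichino, The Gross--Prasad conjecture and local theta correspondence. Invent. Math. 206 (2016).

\bibitem{GQT}
W. T. Gan, Y. Qiu, S. Takeda, The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula. Invent. Math. 198 (2014).

\bibitem{GT}
W. T. Gan, S. Takeda, Theta correspondences for $\mathrm{GSp}(4)$. Represent. Theory 15 (2011).

\bibitem{HD}
C. Halleck-Dub\'e, The weighted fundamental lemma for non-split groups. arXiv:2611.26750.

\bibitem{Ha86}
M. Harris, Arithmetic vector bundles and automorphic forms on Shimura varieties II. Compositio Math. 60 (1986).

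\bibitem{Ha93}
M. Harris, $L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms. J. Amer. Math. Soc. 6 (1993).

\bibitem{Ha07}
M. Harris, Cohomological automorphic forms on unitary groups II: period relations and values of $L$-functions. In: Harmonic Analysis, Group Representations, Automorphic Forms and Invariant Theory, World Scientific, 2007.

\bibitem{HK}
S. Horinaga, H. Kakuhama, Arithmeticity of critical $L$-values for Hilbert--Siegel modular forms in the left half plane and $s=1$. arXiv:2610.23037.

\bibitem{Ic}
A. Ichino, On the Siegel--Weil formula for unitary groups. Math. Z. 255 (2007).

\bibitem{IP}
A. Ichino, K. Prasanna, Periods of quaternionic Shimura varieties. I. Contemp. Math. 762, 2021.

\bibitem{Is}
H. Ishimoto, The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters. Int. Math. Res. Not. (2024).

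\bibitem{Ji}
Y. Jin, On $p$-adic measures for quaternionic modular forms. arXiv preprint, 2022.

\bibitem{KMSW}
T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, Endoscopic classification of representations: inner forms of unitary groups. arXiv:1409.3731.

\bibitem{KV}
M. Kashiwara, M. Vergne, On the Segal--Shale--Weil representations and harmonic polynomials. Invent. Math. 44 (1978).

\bibitem{KMRT}
M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, The Book of Involutions. Amer. Math. Soc. Colloq. Publ. 44, 1998.

\bibitem{KS}
A. Kret, S. W. Shin, Galois representations for general symplectic groups. J. Eur. Math. Soc. 25 (2023).

\bibitem{KR}
S. Kudla, S. Rallis, On the Weil--Siegel formula. J. Reine Angew. Math. 387 (1988).

\bibitem{LPTZ}
J.-S. Li, A. Paul, E.-C. Tan, C.-B. Zhu, The explicit duality correspondence of $(\mathrm{Sp}(p,q),\mathrm{O}^{\ast}(2n))$. J. Funct. Anal. 200 (2003).

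\bibitem{Li}
J. Lin, Factorization of global arithmetic automorphic periods on unitary groups. arXiv:2612.44046.

\bibitem{Mi88}
J. S. Milne, Automorphic vector bundles on connected Shimura varieties. Invent. Math. 92 (1988).

\bibitem{Mi90}
J. S. Milne, Canonical models of (mixed) Shimura varieties and automorphic vector bundles. In: Automorphic Forms, Shimura Varieties and $L$-functions, Vol. I, Academic Press, 1990.

\bibitem{Mo}
C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups. Mem. Amer. Math. Soc. 235 (2015).

\bibitem{Sha}
F. Shahidi, On non-vanishing of twisted symmetric and exterior square $L$-functions for $\mathrm{GL}(n)$. Pacific J. Math. 181 (1997).

\bibitem{Sh81}
G. Shimura, The periods of certain automorphic forms of arithmetic type. J. Fac. Sci. Univ. Tokyo 28 (1981).

\bibitem{Sh83}
G. Shimura, Algebraic relations between critical values of zeta functions and inner products. Amer. J. Math. 105 (1983).

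\bibitem{Sh00}
G. Shimura, Arithmeticity in the Theory of Automorphic Forms. Math. Surveys Monogr. 82, 2000.

\bibitem{SZ}
B. Sun, C.-B. Zhu, Conservation relations for local theta correspondence. J. Amer. Math. Soc. 28 (2015).

\bibitem{Ya13}
S. Yamana, On the Siegel--Weil formula for quaternionic unitary groups. Amer. J. Math. 135 (2013).

\bibitem{Ya14}
S. Yamana, $L$-functions and theta correspondences. Invent. Math. 196 (2014).

\bibitem{Yo95}
H. Yoshida, On a conjecture of Shimura concerning periods of Hilbert modular forms. Amer. J. Math. 117 (1995).

\bibitem{Yo01}
H. Yoshida, Motives and Siegel modular forms. Amer. J. Math. 123 (2001).

\end{thebibliography}
\end{document}
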